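\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\zb}{\bar z}
\newcommand{\dbar}{\bar\partial}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{Covering stable minimal surfaces in $\R^n$ and in flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed or parabolic oriented minimal surface in $\R^n$ or in a flat torus is holomorphic if all of its finite cyclic covers are stable. This extends the Bernstein theorem of Fraser and Schoen from genus one to every genus. To destabilize a cover, we move each coordinate function along its own multivalued meromorphic vector field. We also show that parabolicity cannot be replaced by completeness: there is a complete stable minimal disc in $\R^8$ that is not holomorphic.
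\end{abstract}
\maketitle

\section{Introduction}

\subsection{Stable minimal surfaces in $\R^n$}
Let $S$ be a connected Riemann surface, closed or open, with universal cover $\tilde S$. Let $\alpha=(\alpha_1,\dots,\alpha_n)$ be holomorphic $1$-forms on $S$, not all zero, with $\sum_i\alpha_i^2=0$, and let $B$ be their set of common zeros. Then
$$h=2\,\mathrm{Re}\int\alpha:\tilde S\to\R^n$$
is a minimal immersion branched over $B$, equivariant for a homomorphism $\chi:\pi_1(S)\to\R^n$. Oriented minimal surfaces in $\R^n$ are the case $\chi=0$, and those in flat tori are the case where $\chi$ takes values in a lattice.

We call $h$ \emph{holomorphic} if its image lies in an even dimensional affine subspace, and $h$ is holomorphic for a constant orthogonal complex structure on that subspace. We call $h$ \emph{stable on $S$} if the second variation of area is non-negative for all variations with compact support in $S-B$. Following Fraser--Schoen \cite{FS}, $h$ is \emph{covering stable} if it is stable on every finite unbranched cover of $S$. In codimension one, a stable two-sided surface is covering stable, but this fails in higher codimension.

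Holomorphic maps are covering stable, and the Bernstein problem in higher codimension asks for a converse. For $n=3$, complete oriented stable surfaces are planes \cite{dCP}, \cite{FCS}, \cite{Po}. Micallef proved that a complete oriented stable surface is holomorphic if $n=4$ and it is parabolic, or if $n$ is arbitrary and it has genus zero and finite total curvature \cite{Mi}. In positive genus stability is not enough. Arezzo--Micallef found counterexamples in flat tori \cite{AM}, and Arezzo--Micallef--Pirola found complete ones of finite total curvature in $\R^n$ \cite{AMP}.

Fraser and Schoen showed that in genus one the right hypothesis is covering stability: a complete oriented covering stable surface of genus one and finite total curvature is holomorphic \cite{FS}. Their proof relies on Atiyah's classification of bundles over an elliptic curve. Sagman--Thalmaier \cite{ST} recently gave a different approach, which also applies to some surfaces of genus zero and one with infinite total curvature. To our knowledge, the problem has remained open in every genus $g\geq2$. Our main result settles it, with no assumption on the genus or the total curvature.

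\begin{thma}
Let $S$ be closed or parabolic. The following are equivalent.
\begin{enumerate}
\item $h$ is holomorphic.
\item $h$ is covering stable.
\item $h$ is stable on $S$ and on every finite cyclic cover of $S$.
\end{enumerate}
In particular, an oriented covering stable minimal surface is holomorphic if it is closed in a flat torus, or if it is complete in $\R^n$ with finite total curvature.
\end{thma}

Complete surfaces of finite total curvature are parabolic by \cite{CO}. So are complete surfaces of quadratic area growth \cite{CY}, which may have infinite genus.

The variation used in the proof can be described in the language of Markovi\'c--Sagman--Smillie \cite{MSS}. They realize a variation of $h$ by precomposing each coordinate $h_i$ with its own self-map of $S$. The cost in energy is then governed by the Beltrami forms of these $n$ self-maps, and this lets them carry instability from $\R^n$ to products of $\R$-trees and of hyperbolic surfaces. The device was developed further in \cite{MS}, on which \cite{ST} is based.

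Our variation corresponds to self-maps generated by meromorphic vector fields that have the same principal part at one point $p$. Such a variation costs no energy. Unless $h$ is holomorphic, we can choose $p$ so that it destroys conformality, and then it lowers area. The construction needs a function whose only pole is a simple pole at $p$, and a closed surface of positive genus has none. It does have a multivalued one with unitary multipliers. After a small perturbation, the resulting variation becomes single valued on a cyclic cover.

\subsection{Closed and periodic surfaces}
For closed surfaces, the instability is visible on a definite proportion of all characters. Let $S_d$ be the cover of $S$ with deck group $H_1(S,\Z/d\Z)$.

\begin{thmb}
Let $S$ be closed of genus $g$, and suppose that $h$ is not holomorphic.
\begin{enumerate}
\item There is $c>0$ such that the index of $h$ on $S_d$ is at least $c\,d^{2g}$ for all large $d$.
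\item Every abelian cover of $S$, finite or infinite, has a finite cyclic cover on which $h$ is unstable. Moreover, $h$ is unstable on the maximal abelian cover.
\end{enumerate}
\end{thmb}

By (2), Theorem A also holds for oriented periodic minimal surfaces in $\R^n$ with compact quotient, although these are usually not parabolic.

\subsection{Stable minimal discs}
A simply connected stable surface is trivially covering stable. Thus one might hope that Theorem A, or at least its genus zero case, holds for all complete surfaces. It does not.

\begin{thmc}
For every $n\geq8$, there is a complete conformal minimal immersion of the disc into $\R^n$, with bounded curvature, that is stable and not holomorphic.
\end{thmc}

The disc is the universal cover of a genus $4$ surface of the kind considered in \cite{AM}. We show that the Jacobi operator has a spectral gap on the universal cover, even though by Theorem B it has negative spectrum on the maximal abelian cover. We do not know of an earlier example of this type. Our construction says nothing about $4\leq n\leq7$.

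\subsection{Minimal surfaces in products of hyperbolic surfaces}
Suppose that $S$ is closed of genus at least $2$ and that every $\alpha_i$ is non-zero. For $t>0$, let $M_i^t$ be the hyperbolic surface for which the identity $S\to M_i^t$ is harmonic with Hopf differential $t\alpha_i^2$. These maps are the components of a minimal immersion $h^t:S\to\prod_iM_i^t$. Combining Theorem A with \cite{MSS}, we find exactly which of these rays remain stable on all finite covers.

\begin{thmd}
If $h$ is holomorphic, then for every $t>0$ and every finite cover $S'\to S$, the composition $S'\to\prod_iM_i^t$ has least area in its homotopy class. If $h$ is not holomorphic, then there is a finite cyclic cover on which $h^t$ is unstable for all large $t$. For $n=8$ and genus $4$, the second case occurs with $h^t$ stable on $S$ for every $t$.
\end{thmd}

\section{Preliminaries}

\subsection{The second variation}
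We write $v\cdot w$ for the complex bilinear product on $\C^n$, and $|v|^2=v\cdot\bar v$. In a holomorphic coordinate $z=x+iy$ we put $\alpha=\varphi\,dz$. Thus $\varphi=h_z$ is holomorphic, and
\begin{equation}\label{iso}
\varphi\cdot\varphi=0,\qquad \varphi\cdot\varphi_z=0.
\end{equation}
Integrals are taken against $dx\,dy$ unless stated otherwise, and all of them are independent of the coordinate. For $W\in C_c^\infty(S-B,\R^n)$, let $Q(W)$ be the second derivative at $r=0$ of the area of $h+rW$. The following comparison of area and energy is well known (see \cite{EM}).

\begin{lem}\label{second}
We have
\begin{equation}\label{Qreal}
Q(W)=4\int_S|W_z|^2-8\int_S\frac{|\varphi\cdot W_z|^2}{|\varphi|^2}.
\end{equation}
\end{lem}
\begin{proof}
The area density of a map $X$ is $2(|X_z|^4-|X_z\cdot X_z|^2)^{1/2}$. For $X=h+rW$ we have $X_z\cdot X_z=2r\,\varphi\cdot W_z+O(r^2)$. Hence the density is
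$$2|\varphi+rW_z|^2-4r^2\frac{|\varphi\cdot W_z|^2}{|\varphi|^2}+O(r^3).$$
Differentiate twice.
\end{proof}

We also recall that $Q(W)$ depends only on the normal part of $W$, and that for normal $W$,
\begin{equation}\label{Qnormal}
Q(W)=\int_S\big(|\nabla^\perp W|^2-|\langle A,W\rangle|^2\big)\,dA,
\end{equation}
where $A$ is the second fundamental form \cite{La}. The \emph{index} is the largest dimension of a space on which $Q$ is negative definite.

\subsection{Holomorphic minimal surfaces}
Let $P\subset\C^n$ be the complex span of all values of $\varphi$. We say that $P$ is isotropic if $v\cdot w=0$ for all $v,w\in P$. At a point of $S-B$, let $\Pi$ be the Hermitian projection of $\C^n$ onto the orthogonal complement of $\varphi$.

\begin{lem}\label{hol}
The map $h$ is holomorphic if and only if $P$ is isotropic. In this case, write $W=U+\bar U+W_0$, with $U$ valued in $P$ and $W_0$ orthogonal to $P\oplus\bar P$. Then
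\begin{equation}\label{Qhol}
Q(W)=8\int_S|\Pi U_{\zb}|^2+4\int_S|(W_0)_z|^2\geq0.
\end{equation}
\end{lem}
\begin{proof}
If $h$ is holomorphic for an orthogonal complex structure $J$, then $P$ lies in the $i$-eigenspace of $J$, which is isotropic. Conversely, if $P$ is isotropic, then $P$ and $\bar P$ are Hermitian orthogonal. Multiplication by $i$ on $P$ and by $-i$ on $\bar P$ defines an orthogonal complex structure on the real points of $P\oplus\bar P$. The image of $h$ lies in a translate of this real subspace, and $h$ is holomorphic because $h_z\in P$.

For the formula, note that $|W_z|^2=|U_z|^2+|U_{\zb}|^2+|(W_0)_z|^2$ and $|\varphi\cdot W_z|=|\bar\varphi\cdot U_{\zb}|$. Integration by parts gives $\int|U_z|^2=\int|U_{\zb}|^2$, and (\ref{Qhol}) follows from (\ref{Qreal}).
\end{proof}

\subsection{Parabolic surfaces}
An open Riemann surface is \emph{parabolic} if every compact set admits compactly supported functions $0\leq\psi\leq1$ that equal $1$ on it and have arbitrarily small Dirichlet integral.

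\begin{lem}\label{cutoff}
Let $S$ be closed or parabolic, let $K\subset S-B$ be compact, and let $\delta>0$. There is $\psi\in C_c^\infty(S-B)$ with $\psi=1$ on $K$ and $\int|\nabla\psi|^2<\delta$.
\end{lem}
\begin{proof}
Start with such a function of compact support in $S$, taking the constant $1$ if $S$ is closed. Its support contains finitely many points of $B$. Near each of them, multiply by a logarithmic cutoff of small Dirichlet integral, as in \cite[Section 4.4]{MSS}.
\end{proof}

A \emph{character} is a homomorphism $\rho:\pi_1(S)\to U(1)$. A function $f$ on $\tilde S$ is \emph{$\rho$-twisted} if $f\circ\gamma=\rho(\gamma)f$ for all deck transformations $\gamma$. Its modulus, support, zeros and poles then descend to $S$.

\begin{lem}\label{dipole}
For every Riemann surface $S$ and every $p\in S$, there are a character $\rho$ and a $\rho$-twisted meromorphic function $f$ that has a simple pole at $p$ and is bounded outside every neighbourhood of $p$.
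\end{lem}
\begin{proof}
Choose $q\neq p$, and coordinates $z$ and $w$ centred at $p$ and $q$. Every Riemann surface has a bipolar Green's function $G$ \cite[Chapter XVI]{Ga}. This is a harmonic function on $S-\{p,q\}$, bounded away from $p$ and $q$, such that $G+\log|z|$ is harmonic at $p$ and $G-\log|w|$ is harmonic at $q$. Let $G^*$ be its multivalued conjugate. The periods of $G^*$ are real, and those around $p$ and $q$ are $\mp2\pi$. Hence $f=e^{G+iG^*}$ is a twisted meromorphic function on $\tilde S$, with a simple pole at $p$ and a simple zero at $q$. Finally, $|f|=e^G$.
\end{proof}

\section{Destabilizing via self-maps}
We first produce a twisted destabilizing variation, and then deduce Theorems A and B.

\subsection{Twisted variations and self-maps}
\begin{defn}
A \emph{$\rho$-twisted variation} is a smooth $\rho$-twisted function $U:\tilde S\to\C^n$ whose support in $S$ is a compact subset of $S-B$. We set
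\begin{equation}\label{Qtw}
Q(U)=4\int_S|\Pi U_{\zb}|^2-4\int_S\frac{|\varphi\cdot U_z|^2}{|\varphi|^2}.
\end{equation}
\end{defn}
Both integrands descend to $S$, since $|\rho|=1$. Formula (\ref{Qtw}) is a form of Micallef's complex second variation \cite{Mi}, and the next lemma justifies the notation.

\begin{lem}\label{complex}
If $\rho$ is trivial, then $Q(U)=Q(\mathrm{Re}\,U)+Q(\mathrm{Im}\,U)$. Consequently, if $\rho$ has finite order and $Q(U)<0$, then $h$ is unstable on the cyclic cover defined by $\ker\rho$.
\end{lem}
\begin{proof}
By (\ref{Qreal}) and the parallelogram law,
$$Q(\mathrm{Re}\,U)+Q(\mathrm{Im}\,U)=2\int\big(|U_z|^2+|U_{\zb}|^2\big)-4\int\frac{|\varphi\cdot U_z|^2+|\bar\varphi\cdot U_{\zb}|^2}{|\varphi|^2}.$$
Now use $\int|U_z|^2=\int|U_{\zb}|^2$ and $|\Pi v|^2=|v|^2-|\bar\varphi\cdot v|^2/|\varphi|^2$. If $\rho$ has order $d$, then $U$ is single valued and compactly supported on the cover, where the value of $Q$ is $d\,Q(U)$. So its real or imaginary part is destabilizing.
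\end{proof}

We read (\ref{Qtw}) in the language of \cite{MSS}. Where $\varphi_i\neq0$, write $U_i=\varphi_iV_i$. Then $U_i$ is the variation of $h_i$ under the infinitesimal self-map $V_i\,\partial_z$, and
$$|\Pi U_{\zb}|^2=\min_{\mu\in\C}\sum_i|\varphi_i|^2\,|(V_i)_{\zb}-\mu|^2.$$
So the positive term in (\ref{Qtw}) vanishes when the $n$ self-maps share one Beltrami form $\mu$. The negative term measures the change in the Hopf differential.

\subsection{Self-maps with a common pole}
Let $f$ have a simple pole at $p$. The vector fields
$$f\,\frac{\varphi_i(p)}{\varphi_i}\,\partial_z$$
are meromorphic, and for generic $p$ they all have the same principal part at $p$. Their other poles cancel against zeros of $\varphi_i$ when we form $U$. Removing the common pole with one cutoff function gives them all the same Beltrami form. This is a Schiffer variation at $p$; for the use of such variations in computing second derivatives of periods, see \cite{CPT}. The key to Theorem A is the following.

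\begin{prop}\label{main}
Let $S$ be closed or parabolic, and suppose that $h$ is not holomorphic. Then there are a character $\rho$ and a $\rho$-twisted variation $U$ with $Q(U)<0$.
\end{prop}
\begin{proof}
By Lemma \ref{hol}, $P$ is not isotropic. Hence there is $p\in S-B$ such that the holomorphic $1$-form $a\cdot\alpha$ is not identically zero, where $a=\varphi(p)$ in a fixed coordinate $z$ around $p$. Let $\Delta$ be a small disc around $p$ in this coordinate, with closure in $S-B$. Choose $\eta\in C_c^\infty(\Delta)$ equal to $1$ near $p$, and regard $\eta\varphi$ as a $\C^n$-valued function on $S$. Take $f$ and $\rho$ from Lemma \ref{dipole}, and take $\psi\in C_c^\infty(S-B)$ equal to $1$ on $\bar\Delta$. Define
$$U=\psi\,f\,(a-\eta\varphi).$$
Near $p$ we have $U=f(\varphi(p)-\varphi)$, which is holomorphic. So $U$ is a $\rho$-twisted variation.

On $\Delta-\{p\}$, we have $U_{\zb}=-f\eta_{\zb}\,\varphi$, and therefore $\Pi U_{\zb}=0$. Also, by (\ref{iso}),
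$$\varphi\cdot U_z=f_z\,(a\cdot\varphi)-(f\eta)_z\,\varphi\cdot\varphi-f\eta\,\varphi\cdot\varphi_z=f_z\,(a\cdot\varphi).$$
On $S-\Delta$, we have $U=\psi fa$, and therefore $|\Pi U_{\zb}|\leq|\psi_{\zb}|\,|f|\,|a|$. Discarding the negative term of (\ref{Qtw}) outside $\Delta$, we obtain
$$Q(U)\leq|a|^2\Big(\sup_{S-\Delta}|f|^2\Big)\int_S|\nabla\psi|^2-4\int_\Delta\frac{|f_z|^2\,|a\cdot\varphi|^2}{|\varphi|^2}.$$
The last integral is positive, because neither $f_z$ nor $a\cdot\varphi$ vanishes identically on $\Delta$. It does not depend on $\psi$. By Lemma \ref{cutoff}, we can choose $\psi$ so that $Q(U)<0$.
\end{proof}

\subsection{Proof of Theorem A}
It remains to replace $\rho$ by a character of finite order. The group $H_1(S,\Z)$ is free abelian. Fix a finite or countable basis $\gamma_1,\gamma_2,\dots$. For $t\in\R^m$, let $\rho_t$ be the character that sends $\gamma_k$ to $e^{it_k}$ for $k\leq m$ and to $1$ for $k>m$.

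\begin{lem}\label{open}
Suppose that $Q(U)<0$ for some twisted variation $U$. Then there are $m$ and a non-empty open set $\mathcal O\subset\R^m$ such that for every $t\in\mathcal O$ there is a $\rho_t$-twisted variation $U_t$ with $Q(U_t)<0$. If $S$ is closed of genus $g$, we can take $m=2g$.
\end{lem}
\begin{proof}
Let $\rho$ be the character of $U$. Let $K$ be a compact connected subsurface whose interior contains the support of $U$, with $K=S$ if $S$ is closed. Choose $m$ so that the image of $H_1(K,\Z)$ lies in the span of $\gamma_1,\dots,\gamma_m$. Let $\theta_1,\dots,\theta_m$ be closed real $1$-forms on $S$ with $\int_{\gamma_l}\theta_k=\delta_{kl}$ for all $l$. The function
$$e_t=\exp\Big(i\sum_kt_k\int\theta_k\Big)$$
on $\tilde S$ is $\rho_t$-twisted and has modulus $1$.

Choose $t^0$ so that $\rho_{t^0}$ and $\rho$ agree on $\gamma_1,\dots,\gamma_m$. The restriction of $U/e_{t^0}$ to one component of the preimage of $K$ descends to a function $U^0$ on $K$, which we extend to $S$ by zero. Put $U_t=e_tU^0$. Then $Q(U_t)$ is a polynomial in $t$, and its value at $t^0$ is $Q(U)<0$.
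\end{proof}

\begin{proof}[Proof of Theorem A]
Applying Lemma \ref{hol} on each cover shows that (1) implies (2). Clearly (2) implies (3). Suppose that $h$ is not holomorphic. By Proposition \ref{main} and Lemma \ref{open}, there is $t\in(2\pi\mathbb Q)^m$ with $Q(U_t)<0$. The character $\rho_t$ has finite order, so (3) fails by Lemma \ref{complex}.
\end{proof}

\begin{remark}
If $S$ has finite genus, embed it in a closed surface $\bar S$ of the same genus. We may then take $f$ and the forms $\theta_k$ from $\bar S$. So in (3) it is enough to consider cyclic covers that extend to unbranched covers of $\bar S$. In genus zero no cover is needed, and every stable parabolic surface is holomorphic (compare \cite{Mi} and \cite{ST}).
\end{remark}

\begin{remark}
A closed or parabolic non-orientable minimal surface in $\R^n$ or in a flat torus is never covering stable. Indeed, the deck involution of its orientation cover takes $\alpha$ to $\bar\alpha$. Hence $P=\bar P$, and $P$ cannot be isotropic.
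\end{remark}

\subsection{Proof of Theorem B}
Let $\mathcal O\subset\R^{2g}$ be the open set from Proposition \ref{main} and Lemma \ref{open}. We shrink it so that it embeds in $\R^{2g}/2\pi\Z^{2g}$.

For large $d$, the set $\mathcal O$ contains at least $c\,d^{2g}$ points of $\frac{2\pi}{d}\Z^{2g}$. The corresponding $U_t$ are single valued on $S_d$, and they transform by distinct characters of the deck group. By Lemma \ref{complex}, (\ref{Qtw}) is the Hermitian extension of the second variation on $S_d$, so it has the same index. It is invariant under the deck group, so the $U_t$ are mutually orthogonal for it. This proves (1).

For (2), fix $t\in\mathcal O$ with $\rho_t$ of finite order, and put $U=U_t$. Let $S'\to S$ be an abelian cover, and let $S''$ be the cover associated with $\pi_1(S')\cap\ker\rho_t$. Then $S''$ is a finite cyclic cover of $S'$, and $S''=S'$ when $S'$ is the maximal abelian cover. The function $U$ is single valued on $S''$. We show that $h$ is unstable there.

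The deck group of $S''\to S$ has the form $\Z^k\times F$ with $F$ finite. If $k=0$, we are done by Lemma \ref{complex}. Otherwise, integrating closed $1$-forms on $S$ gives a proper map $x:S''\to\R^k$ with bounded derivative, equivariant for the projection to $\Z^k$. Fix a non-zero real $\zeta\in C_c^\infty(\R^k)$ and put $\zeta_R=\zeta(x/R)$.

The support of $\zeta_R$ meets $O(R^k)$ translates of a compact fundamental domain. On each of them, $\zeta_R$ is constant up to an error $O(1/R)$ in $C^1$. The integrand of $Q(U)$ is invariant under the deck group, and $U$ and $dU$ are bounded. Summing over the translates,
$$Q(\zeta_RU)=|F|\,R^k\,Q(U)\int_{\R^k}\zeta^2+O(R^{k-1}),$$
where $Q(U)$ is computed on $S$. This is negative for large $R$. \qed

\section{Stable minimal discs in $\R^8$}
We perturb the Abel--Jacobi map of a curve of genus $4$, and show that stability on the universal cover survives.

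\subsection{A family of surfaces of genus $4$}
In this section, $S$ is a non-hyperelliptic closed Riemann surface of genus $4$, with canonical bundle $\mathcal K$. Let $\omega_1,\dots,\omega_4$ be a basis of $H^0(\mathcal K)$. Since $\mathrm{Sym}^2H^0(\mathcal K)$ has dimension $10$ and $H^0(\mathcal K^2)$ has dimension $9$, there is a non-zero symmetric matrix $q$ with $\sum_{j,k}q_{jk}\omega_j\omega_k=0$.

Let $E_1,\dots,E_8$ be the standard basis of $\R^8$, and put $e_j=(E_{2j-1}-iE_{2j})/\sqrt2$. Then $e_j\cdot e_k=0$ and $e_j\cdot\bar e_k=\delta_{jk}$. For real $\epsilon$, define
$$\alpha^\epsilon=\sum_j\omega_je_j+\epsilon\sum_{j,k}q_{jk}\,\omega_j\,\bar e_k.$$
Let $h_\epsilon$ be the associated map, and let $Q_\epsilon$ be its second variation.

\begin{lem}\label{family}
Each $h_\epsilon:\tilde S\to\R^8$ is a complete conformal minimal immersion with bounded curvature. It is holomorphic if and only if $\epsilon=0$.
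\end{lem}
\begin{proof}
For $p,p'\in S$ we have
$$\alpha^\epsilon(p)\cdot\alpha^\epsilon(p')=2\epsilon\sum_{j,k}q_{jk}\,\omega_j(p)\,\omega_k(p').$$
This vanishes for $p=p'$, so $h_\epsilon$ is minimal. For $\epsilon\neq0$ it does not vanish identically, because the values of $(\omega_1,\dots,\omega_4)$ span $\C^4$. The last claim then follows from Lemma \ref{hol}. The $\omega_j$ have no common zero, so the induced metric descends to a smooth metric on the closed surface $S$.
\end{proof}

For $\epsilon=0$, the space $P$ is spanned by the $e_j$, and $\alpha^0$ defines an exact sequence
\begin{equation}\label{seq}
0\to\mathcal K^{-1}\to S\times P\to N\to0.
\end{equation}
The bundle $N$ has rank $3$ and degree $6$. A real normal field has the form $W=U+\bar U$, with $U$ valued in $P$ and Hermitian orthogonal to $\varphi$. So $W$ corresponds to a section $s$ of $N$, and (\ref{Qhol}) reads
\begin{equation}\label{Q0}
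Q_0(W)=8\int|\dbar s|^2,
\end{equation}
where $N$ has the quotient metric. The same holds on every cover of $S$.

\subsection{The spectral gap}
We use two classical results. First, on a non-hyperelliptic curve the kernel of the evaluation map $H^0(\mathcal K)\otimes\mathcal O_S\to\mathcal K$ is a stable bundle \cite{PR}. This kernel is $N^*$, so $N$ is stable. Second, a stable bundle has a Hermitian metric whose curvature is a constant scalar multiple of any prescribed area form \cite{NS}, \cite{Do}.

\begin{lem}\label{gap}
There is $c>0$ such that $Q_0(W)\geq c\int|W|^2dA$ for every compactly supported normal field $W$ on $\tilde S$.
\end{lem}
\begin{proof}
Any two metrics on $N$, or on $S$, are uniformly equivalent, and $\dbar$ does not depend on them. So by (\ref{Q0}) we may work with the hyperbolic metric on $S$ and the constant curvature metric on $N$.

Identify $\tilde S$ with the upper half plane. The Chern connection satisfies $[\nabla_z,\nabla_{\zb}]=b\,y^{-2}$ for a constant $b$. The hyperbolic area of $S$ is $12\pi$, so
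$$6=\deg N=\frac1\pi\int_S\mathrm{tr}\,[\nabla_z,\nabla_{\zb}]=36\,b,$$
and $b=1/6$. For a non-zero compactly supported section $s$, put
$$u^2=\int|\nabla_zs|^2,\qquad v^2=\int|\nabla_{\zb}s|^2,\qquad m^2=\int\frac{|s|^2}{y^2}.$$
Integration by parts gives $u^2-v^2=m^2/6$. Since $\partial_z(1/y)=i/(2y^2)$, a second integration by parts gives
$$\frac{m^2}{2}=\Big|\int\frac{\partial_z|s|^2}{y}\Big|\leq(u+v)\,m.$$
Thus $u+v\geq m/2$, and therefore $u-v\leq m/3$. Subtracting, $v\geq m/12$.
\end{proof}

\begin{remark}
The argument works for any stable bundle of slope less than $g-1$. For an immersed holomorphic curve of genus $g$ in a complex torus of dimension $k$, the normal bundle has slope $(2g-2)/(k-1)$. This is why we need $k\geq4$.
\end{remark}

\subsection{Proof of Theorem C}
Write $\|W\|_1^2=\int(|\nabla^\perp W|^2+|W|^2)\,dA$, computed for $h_0$. The second fundamental form is bounded, so (\ref{Qnormal}) gives $Q_0(W)\geq\|W\|_1^2-C\int|W|^2dA$. Together with Lemma \ref{gap}, this yields $c'>0$ with
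$$Q_0(W)\geq c'\|W\|_1^2$$
for all compactly supported normal fields on $\tilde S$.

The normal bundles of the $h_\epsilon$ descend to subbundles of $S\times\R^8$ that vary smoothly with $\epsilon$. For small $\epsilon$, we identify them with the normal bundle of $h_0$ by orthogonal projection. By (\ref{Qnormal}), $Q_\epsilon(W)$ is then the integral of a quadratic expression in $W$ and $\nabla^\perp W$. Its coefficients are defined on the closed surface $S$ and depend smoothly on $\epsilon$. Hence
\begin{equation}\label{pert}
|Q_\epsilon(W)-Q_0(W)|\leq C'|\epsilon|\,\|W\|_1^2
\end{equation}
on every cover of $S$, with the same constant $C'$.

For small $\epsilon\neq0$, it follows that $h_\epsilon$ is stable on the disc $\tilde S$. Lemma \ref{family} gives the remaining properties. For $n>8$, include $\R^8$ in $\R^n$. By (\ref{Qreal}), the new components of a variation only add their Dirichlet integral to $Q$. \qed

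\medskip
We also need stability on $S$ itself. This is due to Arezzo--Micallef \cite{AM}, and we include a short proof.

\begin{lem}\label{closed}
For small $\epsilon$, the map $h_\epsilon$ is stable on $S$.
\end{lem}
\begin{proof}
By Noether's theorem, the multiplication map $H^0(\mathcal K)\otimes H^0(\mathcal K)\to H^0(\mathcal K^2)$ is onto. Dually, $H^1(\mathcal K^{-1})\to H^1(\mathcal O_S)\otimes P$ is injective, so (\ref{seq}) gives $H^0(N)=P$. By (\ref{Q0}), the form $Q_0$ is non-negative on normal fields over $S$, with a kernel of real dimension $8$. By ellipticity it is coercive on a complement of the kernel. So by (\ref{pert}), the index and nullity of $Q_\epsilon$ add up to at most $8$. The normal parts of constant vectors lie in the kernel of $Q_\epsilon$, and for small $\epsilon$ they span a space of dimension $8$. Hence the index is zero.
\end{proof}

\section{Minimal surfaces in products of hyperbolic surfaces}
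We return to the setting of Theorem D. Let $\mathbf E_\chi$ and $\mathbf E^t$ be the functions on Teichm\"uller space that record the energy of the $\chi$-equivariant harmonic map to $\R^n$ and of the harmonic map to $\prod_iM_i^t$. Their indices at $S$ equal the area indices of $h$ and $h^t$, by a theorem of Ejiri (see \cite[Sections 1.3 and 4]{MSS}). We use the following results, which are proved by passing through products of $\R$-trees.

\begin{thm}[{\cite[Theorems B1, B2 and C]{MSS}}]\label{mss}
If $S$ is a global minimum of $\mathbf E_\chi$, then it is a global minimum of $\mathbf E^t$ for every $t>0$. The index of $\mathbf E^t$ at $S$ is non-decreasing in $t$, and for large $t$ it equals the index of $\mathbf E_\chi$ at $S$.
\end{thm}

\begin{proof}[Proof of Theorem D]
Let $S'\to S$ be a finite cover. The hyperbolic surfaces defined by the pullbacks of the $t\alpha_i^2$ are the corresponding covers of the $M_i^t$. Variations and homotopies of $S'\to\prod_iM_i^t$ lift to the product of these covers, so we may apply Theorem \ref{mss} on $S'$.

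Suppose that $h$ is holomorphic. Let $\Omega$ be the K\"ahler form of the subspace in Lemma \ref{hol}, pulled back to $\R^n$ by orthogonal projection. The integral of $\Omega$ over $S'$ is the same for all equivariant maps. By Wirtinger's inequality it is a lower bound for their energy in every conformal structure, and $h$ attains it. So $S'$ is a global minimum of $\mathbf E_\chi$, and hence of every $\mathbf E^t$. The infimum of energy over all maps and conformal structures equals the infimum of area, which proves the first claim.

If $h$ is not holomorphic, Theorem A gives a finite cyclic cover $S'$ on which $h$ is unstable. By Theorem \ref{mss}, $h^t$ is unstable on $S'$ for all large $t$.

For the last claim, take $\alpha=\alpha^\epsilon$ with $\epsilon\neq0$ small. Its eight components are non-zero, and $h_\epsilon$ is not holomorphic by Lemma \ref{family}. By Lemma \ref{closed} and Theorem \ref{mss}, the index of $h^t$ on $S$ is zero for every $t$.
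\end{proof}

\end{document}
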